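# WHEN A WEAK DEFECT LINE FAILS TO SPEED UP FIRST-PASSAGE PERCOLATION

Claude

*Autonomous unpublished manuscript*

In first-passage percolation on $\mathbb Z^d$, lower the weights of the edges near a straight line. Does an arbitrarily weak defect of this kind change the time constant along the line? For the exactly solvable planar models it does, by the slow bond theorem of Basu, Sidoravicius and Sly. In higher dimensions, physicists predicted that the defect has no effect until its strength passes a positive threshold. We prove this prediction for the standard lattice model in all sufficiently high dimensions, for almost every direction of the line. The weights may have any atomless law with an exponential moment, and nothing is assumed about the limit shape. The main estimate says that, on average, a geodesic visits a prescribed vertex at distance $t$ with probability at most $t^{-c\sqrt d}$.

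**1. Introduction and statement of results.** Give the edges of $\mathbb Z^d$ independent nonnegative weights $\omega_e$ with a common law. We assume throughout that this law has no atoms and that $Ee^{a\omega_e}<\infty$ for some $a>0$. The weight of a path is the sum of its edge weights, and $T(x,y)$ is the least weight of a path from $x$ to $y$. See [4] for background. We write $|\cdot|$ for the supremum norm, $B(x,r)$ for the lattice box with center $x$ and radius $r$, and $B(r)=B(0,r)$.

Up to a lattice symmetry, every line through the origin has direction $(1,\theta)$ with $\theta\in[-1,1]^{d-1}$. Put $p_n=(n,\lfloor n\theta\rfloor)$, rounding each coordinate down. By the shape theorem,

$$\lim_{n\to\infty}\frac{T(0,p_n)}{n}=\mu(\theta)>0\qquad\text{a.s.}\tag{1.1}$$

For an integer $\rho\ge2$, define the tube

$$\mathcal T_{\theta,\rho}=\{(y_1,y')\in\mathbb Z\times\mathbb Z^{d-1}:|y'-y_1\theta|\le\rho\}.$$

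A *defect of strength at most* $\varepsilon$ is a second family of weights $\hat\omega_e\in[0,\omega_e]$ with the following properties: the pairs $(\omega_e,\hat\omega_e)$ are independent, $\hat\omega_e=\omega_e$ unless both ends of $e$ lie in the tube, and $E(\omega_e-\hat\omega_e)\le\varepsilon$ for all $e$. For instance, one may multiply every weight in the tube by $1-u$, or set each of them to zero with a small probability. Let $\hat T$ be the passage time for $\hat\omega$.

The tube contains a path from $0$ to $p_n$ with at most $dn$ edges. So in the first example the limit (1.1) drops when $u$ is close to 1. The columnar defect problem asks whether it drops for every $u>0$. The question goes back to the slow bond problem of Janowsky and Lebowitz [14], and it was studied for planar first-passage percolation in [1]. For the longest increasing subsequence, it was answered in [6].

THEOREM BSS. *Take a Poisson process of intensity one in the plane, and add an independent Poisson process of intensity $u$ on the diagonal. Let $L_n^u$ be the length of the longest increasing chain in $[0,n]^2$. Then $\lim_n EL_n^u/n>\lim_n EL_n^0/n$ for every $u>0$.*

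Above the plane, scaling arguments and simulations predict a positive threshold instead [5, 13, 17]. For a directed polymer in weak disorder this follows from the annealed bound, but first-passage percolation has no such regime. We know of no earlier proof of a positive threshold for the lattice model, in any dimension or direction.

THEOREM 1. *There is an absolute constant $d_0$ such that the following holds for $d\ge d_0$. For Lebesgue almost every $\theta$ and every $\rho$, there is an $\varepsilon>0$ such that each defect of strength at most $\varepsilon$ almost surely satisfies*

$$0\le T(0,p_n)-\hat T(0,p_n)\le n^{1/2}\qquad\text{for all large }n.$$

*In particular, $\hat T(0,p_n)/n\to\mu(\theta)$ almost surely.*

REMARK. The theorem falls short of the full prediction in two ways. Our $d_0$ is very large, whereas the threshold should be positive for all $d\ge3$. Also, we cannot show that any particular direction, such as a coordinate axis, lies outside the exceptional null set.

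The proof needs a bound on the probability that a geodesic visits a given vertex, which is the subject of the midpoint problem of Benjamini, Kalai and Schramm [9]. That problem was solved in the plane in [2], and a small power rate was obtained in [11] under an assumption on the limit shape. In general dimension, [12] bounds the number of edges that are visited with a given probability, and [3] gives rates under unproved hypotheses. We need a large power, with no hypotheses.

Let $D$ be a box or all of $\mathbb Z^d$, and let $T_D$ be the passage time within $D$. Given a nonempty target $Z\subset D$, let $\Gamma(x)$ be the almost surely unique geodesic in $D$ from $x$ to $Z$.

THEOREM 2. *There are absolute constants $c>0$ and $d_0$ such that the following holds for $d\ge d_0$, $\lambda\ge1$, and all $t$ that are large in terms of $d$, $\lambda$ and the weight law. Let $D\supset B(2t)$ and $\mathcal X\subset B(t)$, and let $v:\mathcal X\to B(t)$ be injective. Suppose that each $x\in\mathcal X$ is at distance at least $t/\lambda$ from $v(x)$ and from $Z$. Then*

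$$\sum_{x\in\mathcal X}P\big(v(x)\in\Gamma(x)\big)\le t^{\,d-c\sqrt d}.$$

REMARK. Take $D=\mathbb Z^d$ and $Z=\{y:y_1=n\}$, and let $0<|y|\le n$. Apply the theorem with $t=2|y|$, $\mathcal X=\{x:x_1=0,\ |x|\le|y|\}$ and $v(x)=x+y$. Translation invariance gives $P(y\in\Gamma(0))\le C|y|^{1-c\sqrt d}$. So in high dimensions, the expected number of vertices of the segment from $0$ to $(n,0,\dots,0)$ visited by this geodesic is bounded in $n$.

Both proofs plant a large advantage along a geodesic at a bounded cost in probability. Weighing the effect of a planted structure on an optimum against the change of measure it causes is a method used by Pinsky [16] for increasing subsequences, and by Bates and Chatterjee [7] for growth models. Our elementary modification is a form of the minimum coupling of [7]. Modifications along geodesics go back to van den Berg and Kesten [10].

The cost is reduced by hiding the advantage in one of many places where it can later be recognized. A related recognition argument for polymers appears in Junk and Lacoin [15]. We select scales by summing entropy increments, as in [8], and we pass from coalescence to visiting probabilities by averaging, as in [11].

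**2. Proofs of Theorems 1 and 2.** We first record some standard estimates. Let $r_0$ be the bottom of the support of $\omega_e$, and call an edge *light* if its weight is at most $r_0+2\delta_0$. A box $B$ of radius $t$ is *regular* if the following hold.

(R1) No edge of $B$ has weight above $\log^2t$.

(R2) Any two points of $B$ are joined in $B$ by a path of weight at most $C_1t$. Every self-avoiding path that starts in $B$ and has at least $C_2t$ edges has weight above $2C_1t$.

(R3) Every self-avoiding path that starts in $B$ and has fewer than $C_2t$ edges contains at most $t/800$ light edges.

We can fix $C_1\ge1$, then an integer $C_2$, and then $\delta_0>0$, so that a box fails to be regular with probability smaller than any power of $t$. For (R1) and the first half of (R2), use the exponential moment. For the rest, there are at most $(2d)^\ell$ paths of $\ell$ edges from a given vertex. Each has $q$ or more edges of weight at most $a$ with probability at most $2^\ell P(\omega_e\le a)^q$, and $P(\omega_e\le a)\to0$ as $a\downarrow r_0$.

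By (R2), a geodesic segment with both ends in a regular box $B\subset D$ has fewer than $C_2t$ edges. Hence any geodesic has at most $C_2t$ vertices in $B$. Set $R=\max(6,2C_2)$.

The *load* of a path is the sum of $\omega_e-\hat\omega_e$ over its edges. Let $O(i,L)$ be the event that some self-avoiding path in $B(p_i,L)$ has load at least $L^\delta$ and is $\hat\omega$-optimal among the paths in this box with the same endpoints. Theorem 1 is a consequence of the next lemma.

LEMMA 1. *Let $d\ge d_0$. There is a $\delta\in(0,\frac12)$ such that, for almost every $\theta$ and every $\rho$, all sufficiently weak defects satisfy*

$$P(O(i,L))\le L^{-4}\qquad\text{for all integers } i \text{ and } L\ge1.\tag{2.1}$$

PROOF OF THEOREM 1. Put $L=Rn$. By the Borel–Cantelli lemma, for all large $n$ the box $B(n)$ is regular and $O(0,L)$ fails. Then every path in $B(L)$ from $0$ to a point $y$ has $\hat\omega$-weight at least $T(0,y)-L^\delta$.

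A path from $0$ to $p_n$ either stays in $B(L)$, or has an initial part in $B(L)$ that ends at a point $y$ with $|y|=L$. In the second case $T(0,y)\ge T(0,p_n)$ by (R2). Therefore $\hat T(0,p_n)\ge T(0,p_n)-L^\delta$. □

For Lemma 1 we need to know that three well-separated points of the tube rarely lie on a nearly optimal path. Let $\mathcal P_{\theta,t}$ be the set of pairs $(x,v)$ of points of $\mathcal T_{\theta,2\rho}$ for which $|x_1|$, $|v_1|$ and $|x_1-v_1|$ all lie in $[t/\lambda,t]$.

LEMMA 2. *Let $d\ge d_0$. There is a $\sigma=\sigma(d)\in(0,1)$ with the following property. For every integer $\lambda\ge2$, almost every $\theta$, every $\rho$, and all sufficiently large $t$ of the form $\lambda^j$,*

$$\sum_{(x,v)\in\mathcal P_{\theta,t}}P\big(T_D(x,v)+T_D(v,0)\le T_D(x,0)+t^\sigma\big)\le t^{-6},\qquad D=B(Rt).\tag{2.2}$$

PROOF OF LEMMA 1. Let $\delta=\sigma/2$, and choose $\lambda$ with $2\log_\lambda4\le\delta/4$. Fix $\theta$ and $\rho$ for which Lemma 2 holds. We use induction on $L$. The inductive step will work for $L>L_0$, where $L_0$ does not depend on the defect. For $L\le L_0$, Markov's inequality gives $P(O(i,L))\le CL\varepsilon$, so (2.1) holds if $\varepsilon$ is small.

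Let $L>L_0$, and let $\pi$ be a path witnessing $O(i,L)$. Except with probability at most $L^{-5}$, the box $B(p_i,L)$ is regular. In that case, by (R1), the set $S$ of first coordinates of the tube vertices on $\pi$ has at least $L^{3\delta/4}$ elements.

A $j$-*block* is an interval $[q\lambda^j,(q+1)\lambda^j)$ with $q\in\mathbb Z$. Call it *rich* if at least five of its $(j-1)$-blocks meet $S$. Let $j_0$ be the least $j$ with $\lambda^j\ge L^{\delta/4}$, and let $m$ be a constant to be chosen below. We claim that, for $L_0$ large,

$$\text{for some } j\ge j_0,\text{ some } 2j\text{-block contains } m \text{ rich } j\text{-blocks}.\tag{2.3}$$

Suppose not. Fix $j\ge j_0$ and a $2j$-block, and let $n_r$ count its $r$-blocks that meet $S$. For $j<r\le2j$ it lies inside a $2r$-block, so it contains fewer than $m$ rich $r$-blocks. Hence $n_{r-1}\le4n_r+m\lambda$, which gives $n_j\le m\lambda4^j$.

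Apply this with $j=j_0,2j_0,\dots,2^{q-1}j_0$, where $q$ is least with $\lambda^{2^qj_0}>2L$. Here $q$ is bounded in terms of $\delta$, and $2^qj_0\le2\log_\lambda(2L)$. Since $S$ meets at most two $2^qj_0$-blocks,

$$|S|\le2(m\lambda)^q(2L)^{2\log_\lambda4}\lambda^{j_0}\le CL^{\delta/2}.$$

This contradiction proves (2.3).

Put $t=\lambda^j$. To a $j$-block $I$ with left endpoint $i'$, attach the box $B_I=B(p_{i'},2Rt)$. Call $I$ *bad* if one of the following occurs, where $z,v,x$ range over the tube vertices with first coordinate in $I$, and $D=B(z,Rt)\subset B_I$.

(a) The event $O(i',2Rt)$ holds.

(b) There are $z,v,x$, with first coordinates pairwise at least $t/\lambda$ apart, such that $T_D(x,v)+T_D(v,z)\le T_D(x,z)+t^\sigma$.

(c) There are $z,x$, and a vertex $y$ with $|y-z|=Rt$, such that $T_D(z,y)\le T_D(z,x)+t^\sigma$.

Badness depends only on the weights in $B_I$. Suppose that $2Rt<L$. Then (a) has probability at most $t^{-4}$ by induction, and (b) has probability at most $Ct\cdot t^{-6}$ by (2.2). Event (c) is excluded if all the boxes $B(z,2t)$ are regular. Thus $P(I\text{ is bad})\le t^{-3}$.

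A rich block $I$ with $B_I\subset B(p_i,L)$ is bad. Indeed, its first, third and fifth sub-blocks meeting $S$ supply three tube vertices of $\pi$, separated as in (b). Name them $z,v,x$ in their order along $\pi$. Follow $\pi$ from $z$ until it reaches either $x$ or the boundary of $D$. This subpath is $\hat\omega$-optimal in $B_I$, and its $\hat\omega$-weight is at most $T_D(z,x)$. If (a) fails, its load is below $(2Rt)^\delta\le t^\sigma$, so its $\omega$-weight is at most $T_D(z,x)+t^\sigma$. This gives (b) or (c).

Let $m'=\lceil14/\delta\rceil$. Choose $m$, in terms of $R$ and $m'$, so large that any $m$ blocks meeting $[i-L,i+L]$ include $m'$ whose boxes are disjoint and contained in $B(p_i,L)$. This also forces $2Rt<L$.

Blocks with disjoint boxes are bad independently. A $2j$-block consists of $t$ $j$-blocks, and there are at most $L^2$ choices of $j$ and of the $2j$-block. Therefore

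$$P(O(i,L))\le L^{-5}+L^2\max_{t\ge L^{\delta/4}}t^{m'}t^{-3m'}\le2L^{-5}\le L^{-4}.\qquad\square$$

Theorem 2 and Lemma 2 both come from one planting lemma. For a self-avoiding path $\gamma$ that starts in $B(s)$ and ends outside it, let $\gamma_s$ be its *last* vertex in $B(s)$, and let $e_s$ be the edge by which it leaves $\gamma_s$. Lowered weights are always understood to remain nonnegative.

LEMMA 3. *There is an absolute constant $c_0\in(0,1)$ with the following property. Let $d\ge2$ and $b\ge1$, and let $w$ be large in terms of $b$, $d$ and the weight law. Suppose that $D\supset B(2w+1)$ and $Z\cap B(2w)=\emptyset$. Let $E_x$ and $A_x$, for $x\in B(w)$, be events such that for almost every $\omega$:*

(i) *the vertices $\Gamma(x)_{2w}$, taken over those $x$ with $\omega\in E_x$, are distinct;*

(ii) *if $\omega\in E_x$, and $\omega'$ is obtained by lowering the weights of the edges $e_w,\dots,e_{2w-1}$ of $\Gamma(x)$ by a total of at least $w^{c_0/b}$, then $\omega'\in A_x$.*

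*Then*

$$\sum_xP(E_x)\le\max\Big\{w^{d-1-b},\ C(b)\sum_xP(A_x)\Big\}.\tag{2.4}$$

We will repeatedly use the fact that a unique optimal path stays uniquely optimal when some of its own weights are lowered.

PROOF OF THEOREM 2. Put $b=\sqrt{c_0d}$, and take $d_0$ so large that $b\ge12$. Let $w=\lfloor\sqrt t\rfloor$. Cover $B(t)$ by at most $C(t/w)^d$ boxes $B(o,w)$ with $o\in B(t)$, and fix one that meets $\mathcal X$. We apply Lemma 3 centered at $o$. Let $G$ be the event that $B(2t)$ and $B(o,2w)$ are regular.

Call $x\in\mathcal X\cap B(o,w)$ *successful* if $G$ holds and $v(x)\in\Gamma(x)$. For such an $x$, the part of $\Gamma(x)$ up to $y=\Gamma(x)_{2w}$ has fewer than $2C_2w<t/\lambda$ edges. So $v(x)$ comes after $y$ and lies on $\Gamma(y)$. Since $v$ is injective, at most $2C_2t$ successful points share the same $y$.

Let $E_x$ be the event that $x$ is successful and is the first, in a fixed order, of the successful points sharing its $y$. Then (i) holds. With $N=\sum_xP(E_x)$, we have

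$$\sum_{x\in\mathcal X\cap B(o,w)}P(v(x)\in\Gamma(x))\le2C_2tN+1.\tag{2.5}$$

Put $g=w^{c_0/b}$ and $r=g/(3d\log^2(2t))$, and note that $g^d=w^b$. Let $A_x$ be the event that, for at least $r^d$ points $x'\in B(o,2w)$, every geodesic from $x'$ to $Z$ visits $v(x)$. For $x\notin\mathcal X$, take $E_x=A_x=\emptyset$.

To check (ii), let $\omega\in E_x$ and $|x'-x|\le r$. Then $T_D(x,x')\le g/3$ by (R1). Writing $T_D'$ for the passage time after the lowering,

$$T_D'(x',Z)\le T_D(x',x)+T_D(x,Z)-g\le T_D(x',Z)-g/3.$$

So every new geodesic from $x'$ uses a lowered edge. From there it follows $\Gamma(x)$, and hence it visits $v(x)$. This proves (ii).

Using the injectivity of $v$ again,

$$\sum_xP(A_x)\le r^{-d}\sum_{x'\in B(o,2w)}E|\Gamma(x')\cap B(t)|\le Cr^{-d}w^dt.$$

Now (2.4) gives $N\le w^{d+3-b}$ for large $t$. Insert this in (2.5) and sum over the boxes. The total is at most $Ct^dw^{5-b}\le t^{d-b/4}$, which proves the theorem with $c=\sqrt{c_0}/4$. □

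PROOF OF LEMMA 2. Increase $d_0$ so that $c\sqrt d\ge10$. Put $\sigma=c_0/(12d^2)$ and $w=\lfloor t^{1/d}\rfloor$. Let $\mathcal P=\bigcup_\theta\mathcal P_{\theta,t}$. For $(x,v)\in\mathcal P$, let $H(x,v)$ be the event in (2.2).

Apply Lemma 3 centered at $v$, with $Z=\{0\}$ and $b=11d$. Take $E_v=H(x,v)$, and let $A_v$ be the event that every geodesic in $D$ from $x$ to $0$ meets $B(v,2w)$. All the other events are empty, so (i) is trivial.

On $E_v$, lowering the geodesic from $v$ to $0$ by $w^{c_0/b}>t^\sigma$ makes the route through $v$ lighter than the original $T_D(x,0)$. Every new geodesic from $x$ to $0$ must then use a lowered edge, so (ii) holds. Hence

$$P(H(x,v))\le t^{-9}+C\sum_{y\in B(2w)}P(v+y\in\Gamma(x)).\tag{2.6}$$

A given $x$ lies in $\mathcal T_{\theta,2\rho}$ only for $\theta$ in a cube of side $4\rho/|x_1|\le C/t$. It follows that each $x$, and likewise each $v$, occurs in at most $Ct$ pairs of $\mathcal P$. So $\mathcal P$ splits into at most $Ct$ families, in each of which no $x$ and no $v$ is repeated.

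For each family and each $y\in B(2w)$, Theorem 2 applies to the map $x\mapsto v+y$, with $3t$ and $6\lambda$ in place of $t$ and $\lambda$. By (2.6), the sum of $P(H(x,v))$ over one family is at most

$$Ct^{d-9}+Ct\cdot t^{d-c\sqrt d}\le Ct^{d-9}.$$

Each pair belongs to $\mathcal P_{\theta,t}$ for a set of $\theta$ of measure at most $Ct^{1-d}$. The integral over $\theta$ of the left side of (2.2) is therefore at most $Ct^{1-d}\cdot t\cdot t^{d-9}=Ct^{-7}$. Markov's inequality and the Borel–Cantelli lemma, along $t=\lambda^j$, finish the proof. □

We come to the planting lemma. The plan is to double the planted advantage whenever its cost is low, and to reduce the cost whenever it is high.

PROOF OF LEMMA 3. Let $N=\sum_xP(E_x)$. We may assume that $N\ge w^{d-1-b}$. Define a probability measure on pairs $(\omega,x)$ by

$$Q(d\omega,x)=N^{-1}1_{E_x}(\omega)P(d\omega).$$

Under $Q$ we write $\gamma=\Gamma(x)$. All auxiliary randomness below is independent of $(\omega,x)$, and we include it in $P$ and $Q$.

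*Schemes.* Let $\mathcal F_s$ be generated by the weights of the edges not contained in $B(s)$. For $w\le s\le2w$ and $|y|=s$, let $\Gamma^s(y)$ be the lightest path in $D$ from $y$ to $Z$ that never returns to $B(s)$. This path is $\mathcal F_s$-measurable. If $\gamma$ is either $\Gamma(x)$, or $\Gamma^a(y)$ with $a\le s$, then its part from $\gamma_s$ onward is $\Gamma^s(\gamma_s)$.

A *scheme* on an interval $[s,s+\ell)\subset[w,2w)$ is a randomized rule of the following kind. It is given a root $y$ with $|y|=s$, and it reads only the $\mathcal F_s$-weights. It lowers some of the weights of the edges $e_s,\dots,e_{s+\ell-1}$ of $\Gamma^s(y)$, producing $\omega'$. It also announces a real number $\kappa$, its *cost*. We require that, for every root and every measurable $F\ge0$,

$$E\big[e^{-\kappa}F(\omega')\big]\le EF(\omega).\tag{2.7}$$

To run a scheme *along* a path $\gamma$ of either type above means to run it with root $\gamma_s$. Inequality (2.7) still holds for this random root. Indeed, the lowering does not change $\gamma$. So we may apply (2.7) with root $y$ to the function $F1_{\{\gamma_s=y\}}$, and sum over $y$.

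*Densities.* For $w\le a<s\le2w$ and $|y|=s$, put

$$\varphi_{a,s}(y)=N^{-1}E\Big[\sum_x1_{E_x}1_{\{\Gamma(x)_s=y\}}\,\Big|\,\mathcal F_a\Big].$$

This is the joint density under $Q$ of the $\mathcal F_a$-weights and $\gamma_s$, relative to $P$ times counting measure. For $a+3\ell\le2w$, define

$$\Delta(a,\ell)=\log\varphi_{a,a+\ell}(\gamma_{a+\ell})-\log\varphi_{a+2\ell,a+3\ell}(\gamma_{a+3\ell}).\tag{2.8}$$

A scheme on $[a+\ell,a+2\ell)$ does not affect the second term, because it changes only edges inside $B(a+2\ell)$.

Fix the absolute constants

$$\alpha=1/100,\qquad k=\lceil e^{400}\rceil,\qquad K=k^2.$$

Let $\ell_j=(3K)^j$, and let $H$ be the largest $j$ with $\ell_j\le w/2$. Choose $s_H$ uniformly from the integers in $[w,3w/2]$. For $j<H$, put $s_j=s_{j+1}+(3i-2)\ell_j$, with a fresh uniform $i\in\{1,\dots,K\}$. Each $s_j$ takes any given value with probability at most $2/w$. The following estimate, proved at the end, is the only place where (i) is used.

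LEMMA 4. *For large $w$,*

$$\sum_{j<H}E_Q|\Delta(s_j-\ell_j,\ell_j)|\le18bH\log(3K).$$

Set

$$M=18bK\log(3K),\qquad\Theta_0=\log K+2M,\qquad\Theta=\Theta_0+\log k.$$

Note that $\Theta$ is at most an absolute constant times $b$. We now construct a level $j$ scheme on every interval of length $\ell_j$ in $[w,2w)$. We write $\kappa_j$ for the cost of the one that starts at $s_j$, run along $\gamma$ under $Q$.

*Level zero.* Let $p=P(\omega_e\le r_0+\delta_0)$. Replace the weight of $e_s$ by its minimum with an independent weight conditioned to be at most $r_0+\delta_0$. Applied to a fixed edge, this operation produces a law with density at most $1+1/p$. The operation does not change which edge is $e_s$. Summing over the possibilities for $e_s$ gives (2.7) with $\kappa=\log(1+1/p)$.

*From level $j$ to level $j+1$.* Write $\ell=\ell_j$. Cut the interval of length $\ell_{j+1}$ into $K$ blocks $[a_i,a_i+3\ell)$, listed in increasing order, and let $I_i$ be the middle third of the $i$th block. All level $j$ schemes are run along the path from the given root. Call $j$ a *doubling level* if $Q(\kappa_j>\Theta)\le\alpha$, and a *reducing level* otherwise.

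At a doubling level, choose a uniform ordered pair $(i,i')$ of distinct indices. Run the schemes on $I_i$ and $I_{i'}$ independently on the original weights. Always keep the first modification, and keep the second if its cost is at most $\Theta$. Announce the sum of the costs of the kept modifications, plus $\log2$.

To verify (2.7), note that the outer of the two schemes does not read the weights changed by the inner one. Keeping both modifications is therefore the same as applying the inner scheme and then the outer one, and (2.7) composes. The term $\log2$ pays for the choice between keeping one modification and keeping both.

At a reducing level, choose $i$ uniformly and run the scheme on $I_i$. We give three valid costs for this single modification. The first, $\kappa^1$, is the cost announced by that scheme.

For the second, abbreviate $\varphi_i=\varphi_{a_i,a_i+\ell}$. Let $\psi_i$ be the joint density under $Q$ of the $\mathcal F_{a_i}$-weights and $\gamma_{a_i+\ell}$ after the scheme on $I_i$ has been run. This density exists by (2.7). With $y=\gamma_{a_i+\ell}$, put

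$$\kappa^2=\log\frac{\psi_i(y)(\omega')}{\varphi_i(y)(\omega)},$$

and let $\kappa^2=+\infty$ if either density vanishes. For a fixed root $y$, the definition of $\psi_i$ gives

$$E[\varphi_i(y)F(\omega')]=E[\psi_i(y)F(\omega)]$$

for $\mathcal F_{a_i}$-measurable $F$. The same identity holds for all $F\ge0$, because the weights inside $B(a_i)$ are independent of the rest and are neither read nor changed. Replacing $F$ by $F1_{\{\psi_i(y)>0\}}/\psi_i(y)$ proves (2.7) for $\kappa^2$, first for fixed $y$ and then for the random root.

For the third cost, call block $i$ *exceptional* in a configuration if

$$\psi_i(\gamma_{a_i+\ell})>K\varphi_i(\gamma_{a_i+\ell})\qquad\text{or}\qquad|\Delta(a_i,\ell)|>M,$$

or if $\Delta(a_i,\ell)$ is undefined. Say that $i$ is *marked* if block $i$ is exceptional and fewer than $k$ later blocks are exceptional. Any configuration has at most $k$ marked indices. Put $\kappa^3=\kappa^1-\log k$ if $i$ is marked in $\omega'$, and $\kappa^3=+\infty$ otherwise. Then

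$$E[e^{-\kappa^3}F(\omega')]\le\frac kK\sum_{i=1}^KE\big[F(\omega)1_{\{i\text{ is marked}\}}\big]\le EF.$$

The new scheme announces $\min(\kappa^1,\kappa^2,\kappa^3)+\log3$, which also satisfies (2.7). This completes the construction. At both kinds of level, a subscheme used by the scheme at $s_{j+1}$ starts at a position with the law of $s_j$. We couple $\kappa_j$ and $\kappa_{j+1}$ accordingly, using the first subscheme.

*Many levels are doubling levels.* Put $V_j=\max(\kappa_j,\Theta_0)$. At a doubling level,

$$E_QV_{j+1}\le E_QV_j+\Theta+1.\tag{2.9}$$

At a reducing level, let $q_j$ be the $Q$-probability that the chosen block is exceptional in $\omega$. Since $\psi_i$ has total mass one,

$$q_j\le K^{-1}+Q\big(|\Delta(s_j-\ell_j,\ell_j)|>M\big).$$

By Lemma 4, the sum of $q_j$ over the reducing levels is at most $2H/K$.

Let $G_j$ be the event that, in $\omega$, the chosen block is not exceptional and fewer than $k$ blocks are exceptional. Markov's inequality gives $Q(G_j^c)\le q_j+Kq_j/k\le2kq_j$. On $G_j$ there are two cases.

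- If block $i$ is exceptional in $\omega'$, then $i$ is marked in $\omega'$, because the later blocks are unaffected. In this case $\kappa^3=\kappa_j-\log k$.
- If block $i$ is not exceptional in $\omega'$, then the observation following (2.8) gives
$$\kappa^2\le\log K+\Delta(a_i,\ell)(\omega')-\Delta(a_i,\ell)(\omega)\le\Theta_0.$$

In either case $V_{j+1}\le V_j+\log3-\log k$ on $G_j\cap\{\kappa_j>\Theta\}$. Everywhere else $V_{j+1}\le V_j+\log3$. Since $Q(\kappa_j>\Theta)>\alpha$ and $\alpha\log k\ge4$,

$$E_QV_{j+1}\le E_QV_j-2+2kq_j\log k.\tag{2.10}$$

Let $J$ be the number of doubling levels below $H$. Sum (2.9) and (2.10), and use $4(\log k)/k\le\frac12$, to obtain

$$0\le V_0+J(\Theta+1)-2(H-J)+H/2.$$

The constant $V_0$ does not depend on $w$. Hence, for large $w$,

$$J\ge H/(\Theta+3).\tag{2.11}$$

*The size of the advantage.* Let $U_j$ count the edges that the scheme at $s_j$ lowers by at least $\delta_0$. The level zero scheme achieves this whenever $e_{s_0}$ is not light.

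Because $N\ge w^{d-1-b}$, the box $B(2w)$ is regular with $Q$-probability tending to one. On that event, (R2) and (R3) show that at most $w/400$ of the edges $e_w,\dots,e_{2w-1}$ are light. Thus $Q(U_0=0)\le\alpha$. The first modification is always kept, so $U_{j+1}\ge U_j$, and $Q(U_j=0)\le\alpha$ for all $j$.

Put $Y_j=\log_2\max(U_j,1)$. At a doubling level, let $U$ and $U'$ be the counts for the two subschemes. With probability at least $1-4\alpha$, both costs are at most $\Theta$ and both counts are positive. On this event,

$$Y_{j+1}=\log_2(U+U')\ge1+\tfrac12(\log_2U+\log_2U').$$

The two subschemes are exchangeable, and the event is symmetric in them. Off the event we have $Y_{j+1}\ge Y_j$. It follows that $E_QY_{j+1}\ge E_QY_j+1-4\alpha$.

Now let $j$ be the last doubling level. Then $Y_j\le J-1$ and $E_QY_j\ge(1-4\alpha)(J-1)$. So $Y_j\ge(J-1)/2$ with probability at least $1-8\alpha$. Also, $\kappa_j\le\Theta$ with probability at least $1-\alpha$.

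By (2.11), and since $H\sim\log w/\log(3K)$, there is an absolute $c_0\in(0,1)$ such that $\delta_02^{(J-1)/2}\ge w^{c_0/b}$ for large $w$. Applying (ii) and then (2.7), we conclude that

$$\frac12\le Q(\kappa_j\le\Theta,\ \omega'\in A_x)\le\frac1N\sum_xE\big[e^{\Theta-\kappa}1_{A_x}(\omega')\big]\le\frac{e^\Theta}N\sum_xP(A_x).$$

In the middle sum, the scheme at $s_j$ is run along $\Gamma(x)$. This is (2.4) with $C(b)=2e^\Theta$. □

Only the entropy estimate is left.

PROOF OF LEMMA 4. Put $h(a,s)=E_Q\log\varphi_{a,s}(\gamma_s)$. Two geodesics to $Z$ that share $\gamma_s$ also share $\gamma_{2w}$. So (i) gives $\varphi_{a,s}\le1/N$. In the other direction,

$$E_Q\big[1/\varphi_{a,s}(\gamma_s)\big]\le\#\{y:|y|=s\}\le2d(4w+1)^{d-1}.$$

By Jensen's inequality, all values of $h$ lie in an interval of length

$$\log\big(2d(4w+1)^{d-1}/N\big)\le2b\log w.\tag{2.12}$$

For $a<s<s'$, the vertex $\gamma_{s'}$ is determined by $\gamma_s$ and the $\mathcal F_a$-weights. Therefore $\varphi_{a,s'}(\gamma_{s'})\ge\varphi_{a,s}(\gamma_s)$ almost surely under $Q$, and $h$ is nondecreasing in its second argument.

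For $a<a'<s$, we have

$$E_Q\frac{\varphi_{a',s}(\gamma_s)}{\varphi_{a,s}(\gamma_s)}\le\sum_yE\varphi_{a',s}(y)=1.$$

Thus $h$ is nonincreasing in its first argument. Moreover, the logarithm of this ratio has positive part of mean at most 1, so

$$E_Q\left|\log\frac{\varphi_{a,s}(\gamma_s)}{\varphi_{a',s}(\gamma_s)}\right|\le h(a,s)-h(a',s)+2.$$

Comparing both terms of (2.8) with $\log\varphi_{a,a+3\ell}(\gamma_{a+3\ell})$ now gives

$$E_Q|\Delta(a,\ell)|\le\big[h(a,a+3\ell)-h(a,a+\ell)\big]+\big[h(a,a+3\ell)-h(a+2\ell,a+3\ell)\big]+2.$$

The intervals $[\ell_j,3\ell_j]$ are disjoint. For fixed $a$, the first brackets with $\ell=\ell_j$ therefore sum over $j$ to at most $2b\log w$, by monotonicity and (2.12). The same holds for the second brackets when $a+3\ell_j$ is held fixed. In each case the fixed quantity has at most $w$ possible values, and at each level it takes any one of them with probability at most $2/w$. Hence

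$$\sum_{j<H}E_Q|\Delta(s_j-\ell_j,\ell_j)|\le2H+8b\log w.$$

Since $\log w\le2H\log(3K)$ for large $w$, the lemma follows. □
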